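\documentclass[12pt]{article}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\Sat}{\mathcal S}
\newcommand{\bI}{\mathbf I}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bP}{\mathbf P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\lie}[1]{\hat{\mathfrak #1}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\smat}[4]{\left(\begin{smallmatrix} #1 & #2\\ #3 & #4\end{smallmatrix}\right)}
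\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\hgt}{ht}

\title{A reciprocity law for the derived Hecke algebra at $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a split reductive group over $\Qp$ with Coxeter number $h<p-1$. We determine, in every degree, the kernel and the image of Ronchetti's Satake homomorphism for the derived spherical Hecke algebra with $\Z/p^a$ coefficients. We identify the image with an algebra built from the dual group, whose elements are polyvector fields normal to the locus of crystalline Galois representations. For $\mathrm{GL}_n$ we prove that this identification computes the action of derived Hecke operators on patched completed cohomology, at every unobstructed Fontaine--Laffaille residual representation, ordinary or not.
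\end{abstract}

\tableofcontents

\section{Introduction}
Let $\mathrm G$ be a split connected reductive group over $\Zp$ with split maximal torus $\mathrm T$, and put $G=\mathrm G(\Qp)$, $K=\mathrm G(\Zp)$. The Satake isomorphism turns a spherical Hecke operator into a function on Langlands parameters. Local-global compatibility says that the operator acts on automorphic forms through the values of this function.

Venkatesh found counterparts of both statements for the derived Hecke algebra
\[ \HH_G=\Ext^*_{S[G]}\left(S[G/K],S[G/K]\right) \]
with coefficients in a ring $S$ where $p$ is invertible. This algebra acts on the cohomology of arithmetic manifolds by operators which raise the degree.
\begin{thm*}[Venkatesh, \cite{Ve}] Let $S=\Z/l^a$, where $l$ is a prime not dividing the order of the Weyl group $W$ and $l^a$ divides $p-1$. Then $\HH_G\cong\HH_T^W$.
\end{thm*}
His counterpart of local-global compatibility is a \emph{reciprocity law}, which under the hypotheses of the Taylor--Wiles method describes the action in terms of Galois cohomology. Ronchetti began the same program for $S=\Z/p^a$.
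\begin{thm*}[Ronchetti, \cite{Ro}] Let $S=\Z/p^a$ with $p$ large. There is a homomorphism of graded algebras $\Sat:\HH_G\to\HH_T$. In degree $1$ it is injective, and its image is supported within a bounded distance of a Weyl chamber.
\end{thm*}
He left open the determination of the image and the global meaning of these operators. Zhu \cite{Zhu} later asked for a mod $p$ or integral derived Satake isomorphism in terms of Langlands parameters, and the conjectures of Emerton, Gee and Hellmann \cite{EGH} predict that there is one.

In degree $0$ the picture is complete, by work of Herzig \cite{He}, Henniart and Vign\'eras \cite{HV} and Zhu \cite{Zhu0}, and on the Galois side by \cite{CEG} and Lee \cite{Lee}. Heyer \cite{Hey} and Kozio\l\ and P\'epin \cite{KP} constructed derived Satake maps from the left adjoint of parabolic induction, and higher Satake transforms for $\mathrm{GL}_2$ are computed in \cite{BJPS}. The algebra $\HH_G$ for $\mathrm{SL}_2(\Qp)$ is studied in \cite{KOS}, and for $\mathrm{GL}_2(\Qp)$ there is a categorical correspondence \cite{DEG}. Globally, Khare and Ronchetti \cite{KR} studied the derived Hecke action at $p$ on ordinary cohomology.

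In this paper we give a Galois description of the image of $\Sat$ for groups of any rank, and we prove the reciprocity law for $\mathrm{GL}_n$. The answer is that a derived Hecke operator of degree $1$ is a rule which attaches to a crystalline representation a first order deformation, taken modulo the crystalline ones.

\subsection{Statement of results}
From now on $S=\Z/p^a$, the group $\mathrm G$ is not a torus, and $p>h+1$, where $h$ is the largest Coxeter number of a simple factor. Let $X=X_*(\mathrm T)$ and let $\Delta$ be the set of simple roots. We have
\[ \HH_T=S[X]\otimes\Lambda,\qquad \Lambda=\textstyle\bigwedge^*\left(X^*(\mathrm T)\otimes S\right). \]
For $\alpha\in\Delta$ let $\iota_\alpha:\Lambda\to\Lambda$ be contraction with $\alpha^\vee$. For $\lambda\in X$ with $d=\langle\lambda,\alpha\rangle>0$ put
\[ P_{\alpha,\lambda}=e^\lambda+(p-1)\sum_{0<j<d}p^{j-1}e^{\lambda-j\alpha^\vee}+p^de^{\lambda-d\alpha^\vee},\qquad \Omega_{\alpha,\lambda}=\ker\left(p^{d-1}\iota_\alpha\right). \]
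For $d=0$ put $P_{\alpha,\lambda}=e^\lambda$ and $\Omega_{\alpha,\lambda}=\ker\iota_\alpha$. Finally let
\[ \cI_\alpha=\bigoplus_{\langle\lambda,\alpha\rangle\ge0}P_{\alpha,\lambda}\,\Omega_{\alpha,\lambda}\subset\HH_T . \]
We write $T_\lambda\in\HH_G^0$ for the operator attached to $K\lambda(p)K$, and we fix a regular dominant $\lambda_0\in X$.

\begin{thm}\label{image} The image of $\Sat$ is $\bigcap_{\alpha\in\Delta}\cI_\alpha$. Its kernel consists of the $\xi$ such that $T_{m\lambda_0}\xi=0$ for $m$ large, and is zero in degrees $0$ and $1$.
\end{thm}

These congruences have a meaning on the dual side. Let $\hat G\supset\hat B\supset\hat T$ be the dual group over $\Zp$, where $\hat B$ contains the negative root subgroups. Let $\psi$ be the automorphism of $\hat G_{\Qp}$ which is trivial on $\hat T$ and multiplies the root space of $\gamma$ by $p^{-\hgt\gamma}$. It extends to an endomorphism of $\hat B$ over $\Zp$, and we let $\hat B$ act on $\hat G$ by
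\[ b\cdot g=b\,g\,\psi(b)^{-1}. \]
For $\mathrm{GL}_n$, the quotient classifies Fontaine--Laffaille modules whose filtration jumps at $0,\dots,n-1$. For $g\in\hat G$ define
\[ \partial_g=1-p^{-1}\psi^{-1}\Ad(g)^{-1}:\ \lie g\lra\lie g/\lie b . \]
This is defined over $\Zp$, since $p^{-1}\psi^{-1}$ multiplies the root space of a positive root $\gamma$ by $p^{\hgt\gamma-1}$.

\begin{defn} Let $\cA_G$ be the graded algebra, under wedge product, of morphisms $Y:\hat G_S\to\bigwedge^*\lie g_S$ such that $Y(b\cdot g)=\Ad(b)Y(g)$, and such that $Y(g)$ is killed by contraction with $\phi\circ\partial_g$ for every linear form $\phi$ on $\lie g/\lie b$. Restricting to $\hat T$ and projecting to $\bigwedge^*\lie t_S=\Lambda$ gives a homomorphism $\Sat^\vee:\cA_G\to\HH_T$.
\end{defn}
Where $\partial_g$ is surjective, the second condition says that $Y(g)\in\bigwedge^*\ker\partial_g$.

\begin{thm}\label{dual} The map $\Sat^\vee$ is injective and has the same image as $\Sat$. Hence there is a unique homomorphism of graded algebras
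\[ \HH_G\lra\cA_G,\qquad \xi\mapsto Y_\xi, \]
with $\Sat^\vee Y_\xi=\Sat\xi$. It is surjective, and bijective in degrees $0$ and $1$.
\end{thm}

Our main result says that $Y_\xi$ computes the action of $\xi$. Let $\mathrm G=\mathrm{GL}_n$, and let $\OO$ be the ring of integers of a large enough finite extension of $\Qp$, with residue field $\F$. Let $\bar\rho:\mathrm{Gal}_{\Qp}\to\mathrm{GL}_n(\F)$ be Fontaine--Laffaille with jumps $0,\dots,n-1$, and assume that $\Hom(\bar\rho,\bar\rho(1))=0$.

Let $M_\infty$ be the patched module of Caraiani, Emerton, Gee, Geraghty, Pa\v sk\=unas and Shin \cite{CEG}. It has commuting actions of $G$ and of a power series ring $R_\infty$ over the framed deformation ring of $\bar\rho$. Its coinvariants $M_K=(M_\infty)_K$ are free over the crystalline quotient $A=R_\infty/\fa$. Let $g_A\in\mathrm{GL}_n(A)$ be the matrix of the universal Fontaine--Laffaille module. Local Tate duality identifies the normal module $\cN=\Hom_A(\fa/\fa^2,A)$ with $\ker\partial_{g_A}$ (proposition \ref{normal}). On the other hand, the action of $G$ on $M_\infty$ gives a homomorphism
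\[ \Phi:\HH_G\lra\Ext^*_{R_\infty/p^a}(M_K/p^a,M_K/p^a)=\End_A(M_K)\otimes_A\textstyle\bigwedge^*(\cN/p^a). \]

\begin{thm}[Reciprocity law]\label{recip} For every $\xi\in\HH_G$ we have $\Phi(\xi)=1\otimes Y_\xi(g_A)$.
\end{thm}
In particular the action factors through $\Sat$, and the polyvector field through which $\xi$ acts does not depend on the global choices made in constructing $M_\infty$. Here is the consequence in degree $1$ for $\pi=\Hom^{\mathrm{cts}}_{R_\infty}(M_\infty,\F)$, which is a Hecke eigenspace of mod $p$ automorphic forms on a definite unitary group.

\begin{cor}\label{modp} Let $a=1$. There is a natural injection
\[ H^1(K,\pi)\lra\pi^K\otimes H^1(\Qp,\ad\bar\rho)/H^1_f(\Qp,\ad\bar\rho) \]
which sends $v\xi$ to $v\otimes Y_\xi(\bar g)$ for all $v\in\pi^K$ and $\xi\in\HH_G^1$. Here $\bar g$ is the reduction of $g_A$.
\end{cor}

\begin{exmp} Let $\mathrm G=\mathrm{PGL}_2$ and $a=1$, and write $S[X]=\F_p[z^{\pm1}]$. Then $\HH^1_G$ is free over $\HH_G^0=\F_p[z]$ on the class $\xi$ with $\Sat\xi=(z^2-1)\alpha$, a multiple of the class $f_2$ of \cite[example 1]{Ro}. Formula \eqref{slice} below gives
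\[ Y_\xi\begin{pmatrix}\tau&-1\\1&0\end{pmatrix}=\begin{pmatrix}\tau^2+1&-2\tau\\2\tau&-\tau^2-1\end{pmatrix}. \]
For $\tau\neq0,\pm1$ this is $\tau^2-1$ times the direction in which an ordinary representation moves when its weight varies. The formula remains regular and nonzero at $\tau=0$, which corresponds to an irreducible Galois representation.
\end{exmp}

\begin{rem} The kernel of $\Sat$ is not zero: it contains $H^{\dim G}(K,S)$. One expects it to come from higher coherent cohomology of the crystalline locus, and we do not prove this. We also treat only the base field $\Qp$.
\end{rem}

\subsection{Outline of the paper}
Section \ref{notation} fixes the notation. In section \ref{ups} we recall the Satake homomorphism and compute its kernel.

Section \ref{secimage} computes its image, by reduction to semisimple rank $1$. Section \ref{secdual} makes the parallel reduction on the dual side, using extension across codimension $2$, and proves theorem \ref{dual}.

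Section \ref{galois} collects what we need on Galois deformations and on the patched eigenvariety. In section \ref{secrecip} we prove theorem \ref{recip}. The crystalline deformation ring need not have any ordinary point, but it has points of arbitrarily small slope. At these points both sides of the reciprocity law are close to a tangent vector of the eigenvariety. Tangent spaces of eigenvarieties were first related to Venkatesh's conjectures by Hansen and Thorne \cite{HT}.

\section{Notation}\label{notation}
Our hypothesis implies that $p\ge5$ and that $p$ does not divide the index of the root lattice in the weight lattice. Roman letters denote group schemes, italic letters their $\Qp$-points, and a subscript $0$ their $\Zp$-points. Valuations satisfy $\val p=1$.

Let $\mathrm B=\mathrm{TN}$ be the Borel subgroup containing the \emph{negative} root subgroups, and $\mathrm B^+=\mathrm{TN}^+$ its opposite. Thus our dominant cone is the antidominant cone of \cite{Ro}. We use the same conventions in $\hat G$. For $\mathrm{GL}_n$, the groups $\mathrm B$ and $\hat B$ are lower triangular.

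Fix a continuous surjective homomorphism $\Log:\Zp^\times\to\Zp$, to be normalized in section \ref{galois}. The map $\chi\mapsto\Log\circ\chi$ identifies $\Lambda$ with $H^*(T_0,S)$.

Write $p^\lambda=\lambda(p)$ and $K_\lambda=K\cap p^\lambda Kp^{-\lambda}$. For dominant $\lambda$, this group is generated by $T_0$, $N_0$ and the root subgroups $\mathrm U_\beta(p^{\langle\lambda,\beta\rangle}\Zp)$ for $\beta>0$. With $\bI=S[G/K]$, Shapiro's lemma gives
\[ \HH_G=\Ext^*(\bI,\bI)=H^*(K,\bI)=\bigoplus_{\lambda\text{ dominant}}H^*(K_\lambda,S). \]
Here $\Ext$ is taken in smooth $S[G]$-modules. We view a class in $H^i(K,V)$ as a morphism $\bI\to V[i]$ and denote composition by juxtaposition. Thus $\HH_G$ acts on $H^*(K,V)$ on the right.

\section{Satake homomorphism via the universal principal series}\label{ups}
Let $\mathrm{MV}\supset\mathrm B$ be a parabolic subgroup with standard Levi factor $\mathrm M$. Restriction to $M_0$, followed by pushforward along $G/K\to V\backslash G/K=M/M_0$, defines a map
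\[ \Sat^G_M:H^*(K,S[G/K])\lra H^*(M_0,S[M/M_0]). \]
Decomposing $G/K$ into $M_0$-orbits gives the formula of \cite[section 6]{Ro}. We put $\Sat=\Sat^G_T$. Clearly $\Sat=\Sat^M_T\circ\Sat^G_M$. By \cite[lemma 3.6]{He}, for dominant $\lambda$ and $\xi\in H^*(K_\lambda,S)$ we have
\begin{equation}\label{lead}
\Sat\xi\in(\xi|_{T_0})\,e^\lambda+\sum_{\mu<\lambda}\Lambda e^\mu .
\end{equation}

We recall why $\Sat$ is multiplicative. Let $\bP=C_c^\infty(G/T_0N,S)$ be the parabolic induction of $S[X]$. Induction maps $\HH_T$ to $\Ext^*(\bP,\bP)$, with $e^\mu$ acting by $1_C\mapsto1_{Cp^\mu}$. Let $\mathsf s:\bI\to\bP$ send $1_K$ to $1_{KN}$. Consider
\begin{equation}\label{shapiro}
H^*(K,\bP)=H^*(B_0,S[X])\lra H^*(T_0,S[X])=\HH_T .
\end{equation}
By \cite[section 2]{KP}, the characters of $T_0$ in $H^j(N_0,\F_p)$ are given by Kostant's formula. They are the $\varrho-w\varrho$ with $w\in W$ of length $j$, where $\varrho$ is the half sum of the positive roots. For $w\ne1$, such a character pairs with some simple coroot to an integer between $2$ and $h$, so it is nontrivial on $\mathrm T(\F_p)$. By Hochschild--Serre and d\'evissage, \eqref{shapiro} is an isomorphism. It sends $\mathsf s\xi$ to $\Sat\xi$ and $f\mathsf s$ to $f$. Therefore
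\begin{equation}\label{intertwine}
\mathsf s\,\xi=\Sat(\xi)\,\mathsf s,
\end{equation}
and $\Sat$ is a homomorphism.

We now approximate $\bP$ by a compact induction. Let $t=p^{\lambda_0}$ and $N^+_m=t^mN_0^+t^{-m}$. For $m\ge1$ put $K_m=K_{m\lambda_0}=N_m^+T_0N_0$. Let $I$ be the Iwahori subgroup attached to $\mathrm B^+$, and let $\bJ=S[G/I]$. Define maps of $G$-modules
\[ U:\bJ\to\bJ,\quad 1_I\mapsto1_{ItI},\qquad\qquad \mathsf j:\bJ\to\bP,\quad 1_I\mapsto1_{IN}. \]
Since $ItI=\bigsqcup_{u\in N_0^+/N_1^+}utI$ and $IN=N_0^+T_0N$, we have $\mathsf jU=e^{\lambda_0}\mathsf j$. The next lemma is a familiar fact from the theory of ordinary parts.

\begin{lem}\label{colim} The maps $e^{-m\lambda_0}\mathsf j$ give an isomorphism $\varinjlim_U\bJ\cong\bP$. In particular, a class in $H^*(K,\bJ)$ killed by $\mathsf j$ is killed by a power of $U$.
\end{lem}
\begin{proof}
The $m$-th map sends $1_{gt^mI}$ to the characteristic function of $gN_m^+T_0N$. These functions span $\bP$, because translates of the open chart $N_0^+$ cover $G/T_0N$.

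Given $\phi\in\bJ$, the function $U^m\phi$ is a combination of $1_{gt^mI}$ with $g$ in a compact set independent of $m$. Suppose that the images of $1_{gt^mI}$ and $1_{g't^mI}$ have intersecting supports. Then $g^{-1}g'\in N_m^+bN_m^+$, with $b$ in a fixed compact subset of $T_0N$. For $m$ large that subset lies in $t^mIt^{-m}$, so $gt^mI=g't^mI$. Hence $\mathsf j\phi=0$ implies $U^m\phi=0$ for $m$ large. The last assertion holds because $H^*(K,-)$ commutes with direct limits.
\end{proof}

The group $K_m$ fixes $1_{t^mI}$. For $\eta\in H^*(K_m,S)$ put
\[ \gamma_m(\eta)=\cores_{K_m}^K\left(\eta\cup1_{t^mI}\right)\in H^*(K,\bJ),\qquad\gamma_m=\gamma_m(1). \]
The projection $\bJ\to\bI$ sends $\gamma_m$ to $T_{m\lambda_0}$.

\begin{lem}\label{gamma} We have $U\gamma_m(\eta)=\gamma_{m+1}(\eta|_{K_{m+1}})$ and $\mathsf j\gamma_m(\eta)=(\eta|_{T_0})\,e^{m\lambda_0}\,\mathsf s$.
\end{lem}
\begin{proof}
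The first identity is the projection formula, since $U1_{t^mI}=\sum_{k\in K_m/K_{m+1}}k1_{t^{m+1}I}$. For the second, $\mathsf j1_{t^mI}=1_{K_mt^mN}$. A translate $kK_mt^mN$ with $k\in K$ meets $T$ only if $k\in K_m$, and then it meets it in $t^mT_0$. So only the trivial double coset contributes when we apply \eqref{shapiro}.
\end{proof}

\begin{proof}[Proof of theorem \ref{image}: the kernel]
Suppose $\Sat\xi=0$. Then $\mathsf j\gamma_1\xi=0$ by \eqref{intertwine} and lemma \ref{gamma}. So $\gamma_m\xi=U^{m-1}\gamma_1\xi=0$ for $m$ large, and projecting to $\bI$ gives $T_{m\lambda_0}\xi=0$. The converse holds because $\Sat(T_{m\lambda_0})$ is not a zero divisor in $\HH_T$, by \eqref{lead}.

Since $p\ge5$, the root subgroups of $K_\lambda$ consist of commutators with $T_0$. So restriction from $K_\lambda$ to $T_0$ is injective in degrees $0$ and $1$, and then so is $\Sat$ by \eqref{lead}, as in \cite[section 7]{Ro}.
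\end{proof}

\section{The image of the Satake homomorphism}\label{secimage}
Let $\mathrm M_\alpha$ be the standard Levi subgroup with roots $\pm\alpha$.

\begin{lem}\label{rankone} The image of $\Sat^{M_\alpha}_T$ is contained in $\cI_\alpha$.
\end{lem}
\begin{proof}
Write $M=M_\alpha$. Consider classes supported on $\Sigma=M_0p^\lambda M_0/M_0$, where $d=\langle\lambda,\alpha\rangle\ge0$. The group $\Gamma=\mathrm{SL}_2(\Zp)$ acts transitively on $\Sigma\cong\mathbb P^1(\Z/p^d)$. The base point is the line $L_0$ spanned by the second basis vector; call its stabilizer $\Gamma_d$. The $N$-orbit of $p^{\lambda-j\alpha^\vee}$ meets $\Sigma$ in the set of lines which agree with $L_0$ to order exactly $p^{d-j}$. The sizes of these sets are the coefficients of $P_{\alpha,\lambda}$.

The pro-$p$ part of $T_0$ is $\alpha^\vee(1+p\Zp)\times Z$, with $Z$ central in $M$. So the Satake map factors through
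\[ H^*(\Gamma\times Z,S[\Sigma])=H^*(\Gamma_d,S)\otimes H^*(Z,S), \]
and there it is linear over $H^*(Z,S)=\ker\iota_\alpha$. As $1+p\Zp$ has cohomological dimension $1$, only $H^0(\Gamma_d,S)$ and $H^1(\Gamma_d,S)$ contribute. The class $1$ maps to $P_{\alpha,\lambda}$.

Let $\eta\in\Hom(\Gamma_d,S)$ have restriction $\omega$ to the diagonal torus. It kills both root subgroups, so $\eta=0$ if $d=0$. If $d>0$, the root subgroups generate the kernel of the map $\Gamma_d\to(\Z/p^d)^\times$ giving the eigenvalue on $L_0$. So $\eta$ is a function of this eigenvalue, and $p^{d-1}\omega=0$. At another line $L$, the corresponding class on the stabilizer of $L$ is the same function of the eigenvalue on $L$.

A diagonal matrix stabilizing $L$ has the same eigenvalue on $L$ as on $L_0$ if $L\equiv L_0\bmod p$, and the inverse eigenvalue otherwise. Corestriction after restriction is multiplication by the index. Hence each line contributes $\omega$ when $j<d$, and $-\omega$ when $j=d$. Since $p^d\omega=0$, the total is $P_{\alpha,\lambda}\,\omega$.
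\end{proof}

\begin{lem}\label{lift} Let $\lambda$ be dominant. Every $\omega\in\bigcap_\alpha\Omega_{\alpha,\lambda}$ is the restriction of a class in $H^*(K_\lambda,S)$.
\end{lem}
\begin{proof}
For $\alpha\in\Delta$ choose $\chi_\alpha\in X^*(\mathrm T)$ which pairs with $\alpha^\vee$ to a $p$-adic unit and with the other simple coroots to zero. Together with a basis of $X^*(\mathrm G)$, these form a basis of $X^*(\mathrm T)\otimes\Zp$. Put $d_\alpha=\langle\lambda,\alpha\rangle$ and $e_\alpha=\max(d_\alpha-1,0)$.

The character $\chi_\alpha$ extends to the maximal parabolic subgroup containing $\mathrm B$ attached to $\alpha$. The reduction of $K_\lambda$ modulo $p^{d_\alpha}$ lies in that subgroup. So $\Log\circ\chi_\alpha$ extends to a homomorphism $K_\lambda\to\Z/p^{e_\alpha}$. Characters of $\mathrm G$ give homomorphisms $K_\lambda\to\Zp$.

Write $\omega$ as a sum of terms $c\,\chi_1\wedge\dots\wedge\chi_i$ in our basis. For one such term, let $e$ be the minimum of $a$ and of the $e_\alpha$ such that $\chi_\alpha$ occurs in it. The hypothesis says that $p^ec=0$. Take the cup product of the extensions of the $\Log\circ\chi_j$ with coefficients in $\Z/p^e$, and push it forward along the map $\Z/p^e\to S$ sending $1$ to $c$. This class restricts to the given term.
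\end{proof}

\begin{proof}[Proof of theorem \ref{image}: the image]
By transitivity and lemma \ref{rankone}, the image lies in $\bigcap\cI_\alpha$. Let $f\neq0$ lie in this intersection, and let $H$ be the maximum of $\langle\cdot,2\varrho\rangle$ on its support. Let $\omega e^\lambda$ be a term of $f$ where $H$ is attained. It is the highest term of $f$ on each string $\lambda+\Z\alpha^\vee$. So $\lambda$ is dominant and $\omega\in\Omega_{\alpha,\lambda}$ for all $\alpha$. In particular $H\ge0$. By lemma \ref{lift} and \eqref{lead}, we can subtract an element of the image so as to remove all these terms and lower $H$. We conclude by induction on $H$.
\end{proof}

\begin{cor}\label{generic} The image of $\Sat$ contains $e^\mu$ whenever all $\langle\mu,\alpha\rangle\ge a$. There is $T_*\in\HH^0_G$ with
\[ \Sat(T_*)=e^\lambda\prod_{\alpha\in\Delta}(1-e^{-\alpha^\vee}) \]
for some $\lambda$, such that for each $\omega\in\Lambda^1$ there is $\xi_\omega\in\HH_G^1$ with $\Sat\xi_\omega=\Sat(T_*)\,\omega$.
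\end{cor}
\begin{proof}
Let $d=\langle\mu,\alpha\rangle>0$. The element $e^\mu+p^de^{\mu-d\alpha^\vee}$ is an integral combination of the $P_{\alpha,\nu}$. Indeed all of them are invariant under $e^\nu\mapsto p^{\langle\nu,\alpha\rangle}e^{s_\alpha\nu}$, and one can remove highest terms successively. So $e^\mu\in\cI_\alpha$ if $d\ge a$.

If $d\ge a+3$, then $e^\mu(1-e^{-\alpha^\vee})=P_{\alpha,\mu}-pP_{\alpha,\mu-\alpha^\vee}$ in $S[X]$, and $\Omega_{\alpha,\mu}=\Omega_{\alpha,\mu-\alpha^\vee}=\Lambda$. So any $\lambda$ far enough from the walls will do.
\end{proof}

\section{Satake isomorphism via the dual group}\label{secdual}
In this section schemes are over $S$ unless we say otherwise. For a $\hat B$-stable open $O\subset\hat G$, let $\cA(O)$ be defined like $\cA_G$, with $Y$ given only on $O$. The scheme $\hat G$ is flat over $S$, with smooth irreducible special fiber. By d\'evissage, functions are therefore determined on any nonempty open set, and they extend across closed subsets of codimension at least $2$. The same then holds for sections of $\cA$.

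Let $\hat M$ be a standard Levi subgroup, with Borel subgroup $\hat B_M=\hat B\cap\hat M$. Let $\hat V\subset\hat N$ and $\hat V^+\subset\hat N^+$ be the unipotent radicals of the two associated parabolic subgroups, and put $\hat Q=\hat M\hat V^+$. For $g\in\hat M$, the map $\partial_g$ respects the decomposition $\lie g=\lie m\oplus\lie v\oplus\lie v^+$. So restriction and projection give a map $\cA_G\to\cA_M$ through which $\Sat^\vee$ factors.

We construct a partial inverse. The map
\[ \hat B\times^{\hat B_M}\hat Q=\hat V\times\hat Q\lra\hat G,\qquad(u,q)\mapsto u\cdot q \]
reduces modulo $p$ to multiplication, so by flatness it is an open immersion. Let $q\in\hat Q$ have image $\bar q\in\hat M$. The restriction of $\partial_q$ to $\lie m\oplus\lie v^+$, with values in $\lie g/\lie b=\lie m/\lie b_M\oplus\lie v^+$, is block triangular. Its diagonal blocks are the operator $\partial_{\bar q}$ of $\hat M$ and an endomorphism of $\lie v^+$. Let $D_M(q)$ be the determinant of the latter. For $q\in\hat B^+$ we have
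\begin{equation}\label{D}
D_M(q)=\prod_{\gamma\text{ root of }\hat V^+}\left(1-p^{\hgt\gamma-1}e^{-\gamma}(q)\right).
\end{equation}

Let $O_M$ be the open set of points $u\cdot q$ with $D_M(q)$ invertible. It is $\hat B$-stable and contains $O_T$. When $D_M(q)$ is invertible, there is a unique section $s_q:\lie m\to\lie m\oplus\lie v^+$ of the projection such that $\partial_qs_q=\partial_{\bar q}$. By uniqueness it is $\hat B_M$-equivariant, and it is the inclusion when $q\in\hat M$. Thus each $Y\in\cA_M$ gives an element of $\cA(O_M)$, with the same image under $\Sat^\vee$, by the formula
\begin{equation}\label{extend}
u\cdot q\mapsto\Ad(u)\,s_q\left(Y(\bar q)\right).
\end{equation}
The definitions of $D_M$ and $s_q$ also make sense over $\Zp$.

\begin{lem}\label{ord} The map $\Sat^\vee:\cA(O_T)\to\HH_T[1/D_T]$ is bijective, with inverse given by \eqref{extend}. In particular $\Sat^\vee$ is injective on $\cA_G$.
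\end{lem}
\begin{proof}
It suffices to prove injectivity. A section is determined by its values at the $q\in\hat B^+$ with $D_T(q)$ invertible. There $\partial_q$ is bijective on $\lie n^+$, so $\ker\partial_q\cong\lie g/\lie n^+$. We get a map to $\bigwedge^*(\lie g/\lie n^+)$ which is equivariant for conjugation by $\hat T$. The coordinates on $\hat N^+$ are scaled by positive roots, while the weights of the target are sums of negative roots. So the map is constant along $\hat N^+$ and takes values in $\bigwedge^*\lie t$.
\end{proof}

\begin{lem}\label{hartogs} The image of $\cA_G$ in $\HH_T$ is the intersection of the images of the $\cA_{M_\alpha}$.
\end{lem}
\begin{proof}
One inclusion was noted above. If $f$ lies in the intersection, then \eqref{extend} gives sections on the $O_{M_\alpha}$. By lemma \ref{ord} they agree on $O_T$, so they glue. It remains to see that the complement of $\bigcup_\alpha O_{M_\alpha}$ has codimension at least $2$ in the special fiber.

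The cell $\hat Bw\hat B^+$ has codimension equal to the length of $w$, so we need only consider $w=1$ and $w=s_\alpha$. On the open cell, \eqref{D} gives $D_{M_\alpha}\equiv\prod_{\beta\in\Delta,\beta\ne\alpha}(1-e^{-\beta^\vee})\bmod p$. All these functions vanish only where two of the $e^{\beta^\vee}$ equal $1$, which has codimension $2$.

The cell of $s_\alpha$ is irreducible and lies in $\hat V\hat Q$ for $M=M_\alpha$. It is stable under $(u,q)\mapsto(u,zq)$ for $z$ central in $\hat M$. Let $z$ run through a central one parameter subgroup with positive weights on $\lie v^+$. Then $D_M(zq)$ is a polynomial in the inverse of the parameter, with constant term $1$. So $O_{M_\alpha}$ contains a dense open subset of this cell.
\end{proof}

Theorem \ref{dual} now follows from theorem \ref{image} and the next proposition.

\begin{prop} The image of $\cA_{M_\alpha}$ in $\HH_T$ is $\cI_\alpha$.
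\end{prop}
\begin{proof}
The group $\hat M_\alpha$ is the quotient of $\mathrm{SL}_2\times\hat Z$, with $\hat Z$ a torus, by a central subgroup of order at most $2$. Both sides are obtained from those for $\mathrm{SL}_2$ by tensoring with $S[\hat Z]\otimes\bigwedge^*\lie z$ and taking invariants under translation by this subgroup. So let $\hat G=\mathrm{SL}_2$. Write $\diag(z,z^{-1})$ for the points of $\hat T$, and $P_d$ for the $P_{\alpha,\lambda}$ with highest term $z^d$. The algebra $\Lambda$ has basis $1$ and $\alpha=\diag(1,-1)$.

Put $g(\tau)=\smat{\tau}{-1}{1}{0}$. The map $\hat B\times\mathbb A^1\to\hat G$, $(b,\tau)\mapsto b\cdot g(\tau)$, is \'etale, with image the open set where the upper right entry is invertible. This can be checked modulo $p$ on first rows. That open set and $O_T$ together cover $\hat G$ up to codimension $2$. Hence a section over $O_T$ extends to $\hat G$ if and only if its value at $g(\tau)$ is a polynomial in $\tau$.

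Set $\tau=z+p/z$. As $p$ is nilpotent, $S[\tau^{\pm1}]=S[z^{\pm1}]$. We have $g(\tau)=u\cdot q$ with $u=\smat{1}{0}{1/z}{1}$ and $q=\smat{z}{-1}{0}{1/z}$. Write $s_q(\alpha)=\smat{1}{y}{0}{-1}$. The equation $\partial_qs_q(\alpha)=0$ reads $y=y/z^2-2/z$, and so
\begin{equation}\label{slice}
\Ad(u)s_q(\alpha)=\frac1{z-z^{-1}}\begin{pmatrix}z+z^{-1}&-2\\2&-z-z^{-1}\end{pmatrix}.
\end{equation}
In degree $0$ the image is $S[\tau]$, which has basis $(P_d)_{d\ge0}$.

In degree $1$, let $f\in S[z^{\pm1}]$ and put $F=f/(z-z^{-1})$. Since $z+z^{-1}=\tau+(1-p)z^{-1}$, the section attached to $f\alpha$ extends if and only if $F$ and $F/z$ both lie in $S[\tau]$. The elements $h_j=z^j+pz^{j-2}+\dots+p^jz^{-j}$, $j\ge0$, form another basis of $S[\tau]$. With $h_{-1}=0$ they satisfy
\[ h_j/z=h_{j-1}+p^jz^{-j-1},\qquad (z-z^{-1})h_j\equiv P_{j+1}\bmod p^j . \]
A nonzero element of $S[\tau]$ involves a nonnegative power of $z$. So for $F=\sum c_jh_j$, the element $F/z$ lies in $S[\tau]$ exactly when $p^jc_j=0$ for all $j$. In that case $f=\sum c_jP_{j+1}$. These are precisely the elements of $\cI_\alpha$ of degree $1$.
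\end{proof}

\section{Interlude with Galois deformations}\label{galois}
From now on $\mathrm G=\mathrm{GL}_n$, so $p>n+1$, and $\bar\rho$ is as in the introduction. We use the covariant functor $D_{\mathrm{cris}}$. Let $\varpi$ be a uniformizer of $\OO$.

A Fontaine--Laffaille module $D$ with jumps $0,\dots,n-1$ has a basis with $\mathrm{Fil}^iD=\langle e_{i+1},\dots,e_n\rangle$. It is then described by the invertible matrix $g$ with $ge_{i+1}=\varphi_i(e_{i+1})$, and
\[ \varphi=g\,\diag(1,p,\dots,p^{n-1}). \]
A change of basis replaces $g$ by $b\cdot g$. For jumps in an interval of length at most $p-2$, the functor to Galois representations is exact and fully faithful, and is inverse to $D_{\mathrm{cris}}$ after inverting $p$ \cite{FL}. The crystalline deformation ring of $\bar\rho$ is formally smooth of relative dimension $n^2+n(n-1)/2$ \cite[section 2.4.1]{CHT}. As $H^2(\Qp,\ad\bar\rho)=0$, the full framed deformation ring is formally smooth of relative dimension $2n^2$.

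In the construction of \cite{CEG} we take trivial weight and type at the other places above $p$. All the auxiliary local rings are then formally smooth. So $R_\infty$ and $A$ are power series rings over $\OO$, and $\cN$ is free of rank $n(n+1)/2$. Let $\rho_A$ be the universal representation over $A$.

\subsection{The normal module}
For a matrix $y\in\lie g_A$, give $D(1)\oplus D$ the direct sum filtration and the matrix $\smat{g_A}{yg_A}{0}{g_A}$. This is an extension of $D$ by $D(1)$ with jumps in $[-1,n-1]$, so it has a class $[y]\in H^1(\Qp,\ad\rho_A(1))$. It splits exactly when $y\in(1-p^{-1}\Ad\varphi)\lie n$. Under the trace pairing, the map $1-p^{-1}\Ad\varphi:\lie n\to\lie g$ is the transpose of $\partial_{g_A}$. The Tate pairing therefore defines
\[ \theta:H^1(\Qp,\ad\rho_A)\lra\ker\partial_{g_A},\qquad\tr\left(y\,\theta(c)\right)=\langle c,[y]\rangle . \]
This construction is compatible with specialization of $A$. For the trivial character it gives an isomorphism $H^1(\Qp,\Zp)/H^1_f\cong\Zp$. We normalize $\Log$ so that its composition with the cyclotomic character maps to $1$.

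\begin{prop}\label{normal} The map $\theta$ induces an isomorphism $\cN\cong\ker\partial_{g_A}$, and $\partial_{g_A}$ is surjective.
\end{prop}
\begin{proof}
Over $\F$, the kernel of the transpose of $\partial_{\bar g}$ is $\Hom(\bar\rho,\bar\rho(1))=0$. So $\partial_{g_A}$ is surjective, and its kernel is a direct summand of rank $n(n+1)/2$.

A continuous derivation $R_\infty\to A$ gives a first order deformation of $\rho_A$, to which we apply $\theta$. The module $\cN$ is the quotient of the module of derivations by those which kill $\fa$. The latter give classes in $H^1_f$ at each point of characteristic $0$. These are orthogonal to the crystalline classes $[y]$ by \cite[proposition 3.8]{BK}. Such points are dense, so we get a map $\cN\to\ker\partial_{g_A}$. Over $\F$, full faithfulness shows that $y\mapsto[y]$ is injective on $\lie g/(1-p^{-1}\Ad\varphi)\lie n$. By Tate duality our map is surjective over $\F$, and the ranks agree.
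\end{proof}

Let $x:A\to\OO_E$ be a point, with $E/\Qp$ finite. Suppose that the eigenvalues $\phi_1,\dots,\phi_n$ of $\varphi$ at $x$ lie in $E$, and that $\phi_i/\phi_j\ne1,p$ for $i\neq j$. Their ordering defines a $\varphi$-stable flag $\mathcal F$, whose first step has eigenvalue $\phi_1$. We call $(x,\mathcal F)$ \emph{good} if moreover $\mathcal F$ is transverse to the Hodge filtration.

The flag defines a triangulation of the $(\varphi,\Gamma)$-module of $\rho_x$ over the Robba ring, with parameters $\delta_1,\dots,\delta_n$. Let $\omega\in E^n$. We say that a derivation $x':R_\infty\to E$ at $x$ has \emph{type $\omega$} if this triangulation lifts to the deformation $x+\epsilon x'$, with parameters whose restrictions to $\Zp^\times$ are $\delta_i(1+\epsilon\,\omega_i\Log)$.

\begin{lem}\label{tri} If $x'$ has type $\omega$, then $\theta(x')$ preserves $\mathcal F$ and acts by $\omega_i$ on its $i$-th graded piece.
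\end{lem}
\begin{proof}
Let $\mathcal D$ be any crystalline $(\varphi,\Gamma)$-module. An element $y\in D_{\mathrm{cris}}(\mathcal D^*(1))$ defines an extension of filtered $\varphi$-modules, obtained by adjoining $e\in\mathrm{Fil}^0$ with $\varphi e=e+y$. By Berger's equivalence \cite{Be} it gives a class in $H^1(\mathcal D^*(1))$. Transposing under Tate duality \cite{Liu} gives a map $H^1(\mathcal D)\to D_{\mathrm{cris}}(\mathcal D)$. It is natural in $\mathcal D$, and it is $\theta$ for $\ad\rho_x$.

The class of $x'$ comes from the submodule $\mathcal D$ of endomorphisms preserving the triangulation, and $D_{\mathrm{cris}}(\mathcal D)$ is the stabilizer of $\mathcal F$. Now apply naturality to the inclusion of $\mathcal D$ and to its $n$ diagonal projections onto the trivial module, and use the normalization of $\Log$.
\end{proof}

\subsection{The patched module}
For $E$ as above let $\Pi=\Hom^{\mathrm{cts}}_\OO(M_\infty,E)$, with unit ball $\Pi^0$. Let $T_i$ be the Hecke operator of $\diag(p,\dots,p,1,\dots,1)$, with $i$ entries equal to $p$. For $\omega\in E^n$ and $b\in B_0^+$ write $\omega(b)=\sum\omega_i\Log b_{ii}$. We use only the following properties of $M_\infty$.

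\begin{fact}\label{patch}
\begin{enumerate}
\item The module $M_\infty$ is projective over $\OO[[K]]$, and $M_K$ is finite free over $A$. The operator $T_i$ acts on the dual of $M_K$ by $p^{-i(i-1)/2}\tr\bigwedge^i\varphi\in A$.
\item Let $(x,\mathcal F)$ be good, and put $z=(p^{1-i}\phi_i)_i\in\hat T(E)$. Let $w\in\Pi^I$ be a nonzero vector on which $R_\infty$ acts through $x$, and on which $[Ip^\lambda I]$ acts by $e^\lambda(z)$ for all dominant $\lambda$. Then for each $\omega\in E^n$ there are a derivation $x'$ of type $\omega$ and a locally analytic vector $w'\in\Pi$ with
\[ rw'=x(r)w'+x'(r)w\quad(r\in R_\infty),\qquad bw'=w'+\omega(b)w\quad(b\in B_0^+). \]
\end{enumerate}
\end{fact}
\begin{proof}
Projectivity is proved in \cite[section 2]{CEG}. Section 4 of that paper gives the Hecke action, and shows that $M_K$ is maximal Cohen--Macaulay over $A$. It is free because $A$ is regular.

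For the second part we use the patched eigenvariety of Breuil, Hellmann and Schraen \cite{BHS1,BHS2}, in the version for one place of \cite[section 4]{Di}. The Jacquet module, with respect to $B^+$, of the $R_\infty$-analytic vectors of $\Pi$ is dual to the sections of a coherent sheaf $\mathcal M$. This sheaf is Cohen--Macaulay, and its support is a union of irreducible components of the product of the trianguline variety with a polydisc. The parameters differ from the character of $T$ by a fixed twist.

The vector $w$ is a linear form on the fiber of $\mathcal M$ at $(x,\delta)$. Since $(x,\mathcal F)$ is good, this point lies in the regular trianguline locus. There the variety and its map to weight space are smooth \cite[section 2]{BHS1}, and the triangulation extends over a neighborhood \cite[section 6.3]{KPX}. So $\mathcal M$ is locally free near the point, and there is a tangent vector with weight derivative $\omega$, which gives an $x'$ of type $\omega$. Extend $w$ to an $E[\epsilon]$-linear form on the restriction of $\mathcal M$ to this tangent vector. The result is an $N_0^+$-invariant eigenvector $w+\epsilon w'$ with the stated properties.
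\end{proof}

The function $p^{-i(i-1)/2}\tr\bigwedge^i\varphi$ on $\hat G$ is invariant, and its restriction to $\hat T$ is $\Sat(T_i)$. So part 1 is theorem \ref{recip} in degree $0$. We denote a Hecke operator and the corresponding element of $A$ by the same letter.

An operator which is nonzero modulo $p$ has nonzero image in $A/\varpi$. Otherwise its function would vanish on every deformation of $\bar g$ over an Artinian $\F$-algebra, and hence on $\hat G_\F$.

\section{The reciprocity law}\label{secrecip}
We first define $\Phi$. Let $\Pi_c=\Hom^{\mathrm{cts}}_\OO(M_\infty,\OO/p^c)$. It has no higher $K$-cohomology, so $R\Hom_G(\bI,\Pi_a)=\Pi_a^K$ in the derived category of $R_\infty/p^a$-modules. Thus $\xi\in\HH_G^i$ gives a self-extension of $\Pi_a^K$ of degree $i$, and $\Phi(\xi)$ is its Matlis dual. As $R_\infty$ is a power series ring over $A$, the $\Ext$-algebra of $M_K/p^a$ has the form stated in the introduction. In degree $1$, the identification records how $\fa$ acts on an extension.

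Concretely, let $r\in\fa$. It kills $\Pi_c^K$, so the connecting map $(r\Pi_c)^K\to H^1(K,\Pi_c[r])$ is bijective. Let
\[ \kappa_r:H^1(K,\Pi_c[r])\lra\Pi_c^K \]
be given by its inverse: it sends the class of $k\mapsto kW-W$ to $rW$. It commutes with $R_\infty$, with Hecke operators of degree $0$, and with change of coefficients. For $\xi\in\HH_G^1$, the value of $\Phi(\xi)$ at $r$ is the transpose of the endomorphism $v\mapsto\kappa_r(v\xi)$ of $\Pi_a^K$.

\subsection{Derived Hecke operators at a point of small slope}
Let $\omega\in\Zp^n$. The group $K_m$ is lower triangular modulo $p^m$, so $k\mapsto\sum\omega_i\Log k_{ii}$ is a homomorphism $K_m\to\Z/p^{m-1}$, which we also call $\omega$. Hence $\gamma_m(\omega)$ is defined with coefficients in $\Z/p^{m-1}$. The point of the next proposition is that its precision does not depend on the size of $w'$, over which we have no control.

\begin{prop}\label{key} Let $w,w',x'$ be as in fact \ref{patch}, with $w\in\Pi^0$. Suppose that $\chi=e^{\lambda_0}(z)$ has $\val\chi<1$. Then for all $r\in\fa$ and $m\ge2$,
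\[ \kappa_r\left(w\gamma_m(\omega)\right)\equiv x'(r)\,w\gamma_m\mod p^{m-2}\Pi^0 . \]
\end{prop}
\begin{proof}
Lift the left hand side from $\Pi^0/p^{m-1}$ to $\Pi^0$, and let $d_m\in\Pi$ be the difference of the two sides. Since $wU=\chi w$, lemma \ref{gamma} gives
\begin{equation}\label{cauchy}
d_{m+1}\equiv\chi d_m\mod p^{m-1}\Pi^0 .
\end{equation}

Next we show that $\val d_m\ge m-C$ for a constant $C$. As $w'$ is locally analytic, there is an integer $C\ge1$ such that $p^Cw'\in\Pi^0$, and such that $\val(kw'-w')\ge m-C$ whenever $k\equiv1\bmod p^m$. For $k\in K_m$, the element $t^{-m}kt^m$ is the product of an element of $B_0^+$ and an element congruent to $1$ modulo $p^m$. Therefore
\[ kt^mw'-t^mw'\equiv\omega(k)\,t^mw\mod p^{m-C}\Pi^0\qquad(k\in K_m). \]
Put $W=\sum_{k\in K/K_m}kt^mw'$, for a choice of representatives. Modulo $p^{m-C}\Pi^0$, its coboundary is the corestriction cocycle representing $w\gamma_m(\omega)$. Choose $W_0\in\Pi^0$ whose coboundary is this cocycle modulo $p^{m-1}$. Then $W-W_0$ is fixed by $K$ in $p^{-C}\Pi^0/p^{m-C}\Pi^0$, so it is killed by $r$ there. Since $rW=x'(r)\,w\gamma_m$, the bound follows.

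As $\val\chi<1$, the bound shows that $\chi^{-j}d_{m+j}$ tends to $0$. So
\[ d_m=\sum_{j\ge0}\chi^{-j-1}\left(\chi d_{m+j}-d_{m+j+1}\right). \]
By \eqref{cauchy}, every term has valuation at least $(m+j-1)-(j+1)=m-2$.
\end{proof}

\subsection{Points approaching the Gauss point}
Write $A=\OO[[y_1,\dots,y_s]]$, and choose positive reals $c_1,\dots,c_s$ linearly independent over $\mathbb Q$. Choose points $x_\nu$, over finite extensions of $\Qp$, such that $\nu\val y_i(x_\nu)\to c_i$ as $\nu\to\infty$.

Let $f\in A\setminus\varpi A$. Among its monomials with unit coefficient there is exactly one of least weight for the $c_i$, and for $\nu$ large it dominates $f(x_\nu)$. So $\val f(x_\nu)\to0$. It follows that for any $f\in A$,
\begin{equation}\label{gauss}
f\in p^aA\iff\val f(x_\nu)\ge a-o(1).
\end{equation}
From now on $x=x_\nu$ with $\nu$ large, and $o(1)$ refers to $\nu\to\infty$. We write $g=g_A(x)$. Any fixed Hecke operator over $\Zp$ which is nonzero modulo $p$ has valuation $o(1)$ at $x$. We fix a lift of $T_*$ to $\Zp$.

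\begin{lem}\label{galside} Order the eigenvalues of $\varphi$ at $x$ by increasing valuation. Then $(x,\mathcal F)$ is good and $\val z_i=o(1)$. If $x'$ has type $\omega\in\Zp^n$, then $Y_{\xi_\omega}(g)$ and $T_*(x)\,\theta(x')$ agree up to an error of valuation at least $a-o(1)$.
\end{lem}
\begin{proof}
The coefficients of the characteristic polynomial of $\varphi$ are $\pm p^{i(i-1)/2}T_i(x)$. Its Newton polygon shows that the eigenvalues lie in $E$ and that $\val\phi_i=i-1+o(1)$.

The matrix $p^{-i(i-1)/2}\bigwedge^i\varphi$ is integral, and all its columns except that of $e_1\wedge\dots\wedge e_i$ are divisible by $p$. Let $y$ be a primitive eigenvector with eigenvalue $z_1\cdots z_i$, and let $y_1$ be its coordinate on $e_1\wedge\dots\wedge e_i$. Then $z_1\cdots z_i\,y$ is congruent modulo $p$ to $y_1$ times that column, so $\val y_1=o(1)$. These vectors $y$ are the Pl\"ucker coordinates of $\mathcal F$. So $\mathcal F$ is transverse to the Hodge filtration, and it is the translate of the standard flag by an element $u\in\hat N(E)$ with entries of valuation at least $-o(1)$. Then $g=u\cdot q$, where $q=u^{-1}g\psi(u)\in\hat B^+(E)$ has diagonal $z$ and entries obeying the same bound.

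Hence any fixed function on $\hat N\times\hat B^+$ over $\Zp$ has valuation at least $-o(1)$ at $(u,q)$. On this scheme $T_*\equiv e^\lambda D_T\bmod p$, by \eqref{D} and lemma \ref{ord}. So $\val D_T(q)=o(1)$. In particular $\phi_{i+1}\ne p\phi_i$, and $(x,\mathcal F)$ is good. The bound $-o(1)$ now holds for every fixed element of $\mathcal B=\Zp[\hat N\times\hat B^+][1/D_T]$.

By lemma \ref{tri} and the uniqueness of $s_q$, we have $\theta(x')=\Ad(u)s_q(\omega)$. By lemma \ref{ord}, a lift of $Y_{\xi_\omega}$ to $\Zp$ is congruent to $T_*\Ad(u)s_q(\omega)$ modulo $p^a\mathcal B\otimes\lie g$. Evaluating at $(u,q)$ finishes the proof.
\end{proof}

\begin{lem}\label{autside} Fix $r\in\fa$ and $\omega\in\Zp^n$. Let $v\in(\Pi^0)^K$ be a nonzero vector on which $R_\infty$ acts through $x$. There is an $x'$ of type $\omega$ such that $\kappa_r(v\xi_\omega)$ and $T_*(x)\,x'(r)\,v$ agree up to an error of valuation at least $a-o(1)$, uniformly in $v$.
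\end{lem}
\begin{proof}
For $m>a$ consider the classes $\gamma_m\xi_\omega$ and $\gamma_m(\omega)T_*$ in $H^1(K,\bJ)$, with coefficients in $S$. By \eqref{intertwine} and lemma \ref{gamma}, the map $\mathsf j$ sends both to $e^{m\lambda_0}\Sat(T_*)\,\omega\,\mathsf s$. By lemmas \ref{colim} and \ref{gamma}, we can fix $m\ge a+2$, independent of $x$, such that
\begin{equation}\label{relation}
\gamma_m\xi_\omega=\gamma_m(\omega)T_* .
\end{equation}

We now stabilize $v$. The representation generated by $v$ is a quotient of the universal spherical module with the Satake parameter of $x$. On the $I$-invariants of that module, the operators $[Ip^\lambda I]$ with $\lambda$ dominant have one system of eigenvalues for each ordering of the $\phi_i$. For our ordering, $U$ has eigenvalue $\chi=e^{\lambda_0}(z)$, of valuation $o(1)$. For the other orderings its eigenvalues $\chi'$ have valuation at least $1-o(1)$. So
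\[ w=v\prod_{\chi'}(U-\chi')\in\Pi^0 \]
satisfies the eigenvalue conditions of fact \ref{patch}. Since $vU^j\gamma_m=T_{(m+j)\lambda_0}(x)v$, we have $w\gamma_m=\beta v$, where $\beta$ differs from $T_{(m+n!-1)\lambda_0}(x)$ by an element of valuation at least $1-o(1)$. Hence $\val\beta=o(1)$, and $w\neq0$.

Take $x'$ as in fact \ref{patch}. By \eqref{relation} and proposition \ref{key}, modulo $p^a\Pi^0$ we have
\[ \beta\,\kappa_r(v\xi_\omega)=\kappa_r\left(w\gamma_m(\omega)\right)T_*=T_*(x)\,\kappa_r\left(w\gamma_m(\omega)\right)=T_*(x)\,x'(r)\,\beta v . \]
The middle equality holds because $\kappa_r(w\gamma_m(\omega))$ is a $K$-fixed vector on which $R_\infty$ acts through $x$. Now divide by $\beta$.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of theorem \ref{recip}]
First let $\xi=\xi_\omega$, and fix $r\in\fa$. By proposition \ref{normal}, evaluation at $r$ is a linear form on the direct summand $\ker\partial_{g_A}$ of $\lie g_A$. Extend it to $\lie g_A$. At $x$ it sends $\theta(x')$ to $x'(r)$.

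Evaluating $\Phi(\xi)-1\otimes Y_\xi(g_A)$ at $r$ gives an endomorphism of $M_K/p^a$. Lift it to a matrix over $A$. The vectors $v$ of lemma \ref{autside} are the nonzero linear forms on $M_K\otimes_{A,x}\OO_E$. So lemmas \ref{galside} and \ref{autside} show that every entry of the matrix has valuation at least $a-o(1)$ at $x$. By \eqref{gauss} the entries lie in $p^aA$. This proves the theorem for $\xi_\omega$.

Both sides of the theorem are ring homomorphisms, so they agree on the subring $\HH'$ generated by $\HH^0_G$ and the $\xi_\omega$. Let $\xi\in\HH^i_G$ be arbitrary. By corollary \ref{generic}, for $\mu$ far from the walls there is $T'\in\HH_G^0$ with $\Sat(T')=e^\mu\Sat(T_*)^i$, and $\Sat(T'\xi)\in\Sat(\HH')$. By the description of the kernel in theorem \ref{image}, we get $T_{m\lambda_0}T'\xi\in\HH'$ for $m$ large. The operator $T_{m\lambda_0}T'$ has nonzero image in $A/\varpi$, so it is not a zero divisor on the free $A/p^a$-module in which $\Phi$ takes values. Cancelling it gives the theorem for $\xi$.
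\end{proof}

\begin{proof}[Proof of corollary \ref{modp}]
Let $\mathfrak m$ be the maximal ideal of $R_\infty$, and let $\bar\Pi=\Hom^{\mathrm{cts}}_\OO(M_\infty,\F)$. A class in $H^1(K,\pi)$ is the coboundary of some $W\in\bar\Pi$, and $r\mapsto rW$ is an $R_\infty$-linear map $\mathfrak m\to\bar\Pi^K$. Its restriction to $\fa$ is independent of the choice of $W$. It is an element of $\pi^K\otimes\cN/\mathfrak m\cN$, and $\cN/\mathfrak m\cN=H^1/H^1_f$.

Suppose this restriction vanishes. Since $\bar\Pi^K$ is an injective $A/\varpi$-module, there is $W_0\in\bar\Pi^K$ with $rW=rW_0$ for all $r\in\mathfrak m$. Then $W-W_0\in\pi$, so the class is zero. This gives the injection. It sends $v\xi$ to the map $r\mapsto\kappa_r(v\xi)$, which is $v\otimes Y_\xi(\bar g)$ by theorem \ref{recip}.
\end{proof}

\begin{rem} Let $L$ be a finitely generated $R_\infty/p^a$-module. By the definition of $\Phi$ and theorem \ref{recip}, an operator $\xi$ acts on
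\[ H^*\left(K,R\Hom_{R_\infty/p^a}(L,\Pi_a)\right)=\Ext^*_{R_\infty/p^a}(L,\Pi_a^K) \]
by Yoneda product with $Y_\xi(g_A)$. The cohomology of arithmetic manifolds for $\mathrm{GL}_n$ over a CM field is expected to have this form, with the patched module of Gee and Newton \cite{GN}. We have not verified the analogue of fact \ref{patch} for that module.
\end{rem}

\end{document}
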